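\documentclass[12pt]{article}

\usepackage{amssymb,latexsym,amsmath}
\usepackage{theorem}
\usepackage[english]{babel}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{cor}[lemma]{Corollary}
\theorembodyfont{\rm}
\newtheorem{remark}[lemma]{Remark}
\newenvironment{proof}{{\sc Proof:}}{{\hspace*{\fill} $\square$\\}}
\numberwithin{equation}{section}

\def\P{\mathbb P}
\def\C{\mathbb C}
\def\Q{\mathbb Q}
\def\Z{\mathbb Z}
\def\Qb{\overline{\mathbb Q}}
\def\cM{\mathcal M}
\def\cK{\mathcal K}
\def\cO{\mathcal O}
\def\cP{\mathcal P}
\def\cV{\mathcal V}
\def\cZ{\mathcal Z}
\def\hW{\mathsf h}
\newcommand{\ol}{\overline}
\DeclareMathOperator{\wt}{wt}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\im}{Im}

\title{\bf A uniform bound for non-simple Weierstrass points}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
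\maketitle

\begin{abstract}
\noindent
For a function field of genus $g\geq 2$ in characteristic zero, we prove that every divisor has at most $c(g)$ Weierstrass points of weight greater than one, where $c(g)$ depends only on $g$. This determines the number of distinct Weierstrass points of any order up to a bounded error, and it contains the uniform Manin--Mumford theorem. As an application, we describe the gaps at all but boundedly many totally ramified places of a Kummer extension with non-rational base.

\vspace{0.5cm}
\noindent
MSC2020 Subject Classification Numbers: Primary 14H55, 11G50; Secondary 14G40, 14K12, 11R58.
\end{abstract}

\section{Introduction}

Let $F$ be a function field of genus $g\geq 2$ over an algebraically closed field $K$ of characteristic zero, and let $D$ be a divisor of $F$ with $r=\ell(D)\geq 1$. At a place $P$, the effective divisors equivalent to $D$ have exactly $r$ different multiplicities $j_0<\dots<j_{r-1}$, the {\em orders} of $D$ at $P$. The {\em weight} of $P$ is $\wt_D(P)=\sum (j_i-i)$. The places of positive weight are the {\em Weierstrass points} of $D$, and those of weight one are called {\em simple}. A canonical divisor $\cK$ gives the ordinary Weierstrass points, and $n\cK$ gives the Weierstrass points of order $n$.

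The sum of all weights is given by a classical formula. The individual weights, and hence the number of distinct Weierstrass points, are much harder to find. Towse \cite{Tw} and Abd\'on, Borges and Quoos \cite{ABQ} computed weights at totally ramified places of Kummer extensions of $K(x)$, and measured the share of the total carried by these places. Whether the points of higher order on a {\em general} curve are simple was studied by Lax \cite{Lax} and by Cukierman and Fong \cite{CF}. On an arbitrary curve, a point of higher order has weight at most $g(g+1)/2$ (see \cite{HO}), and this determines the number of such points only up to a factor $g(g+1)/2$.

Our main result, Theorem \ref{main}, states that {\em every divisor of $F$ has at most $c(g)$ non-simple Weierstrass points}. The constant depends neither on the curve, nor on the divisor, nor on its degree. In particular, every curve of genus $g$ has
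$$g(g-1)^2(2n-1)^2-O_g(1)$$
distinct Weierstrass points of order $n$.

Mumford \cite{Mu} proposed to view the Weierstrass points of high order as the analogue of the torsion points of an elliptic curve, and Neeman \cite{Ne} proved that they equidistribute. On an elliptic curve all Weierstrass points are simple, and Theorem \ref{main} is the corresponding statement in higher genus. For divisors $D=mP_0$ it implies that a curve of genus $g$ contains at most $c(g)$ torsion points of its Jacobian. This is Raynaud's theorem \cite{Ra} in the uniform version of K\"uhne \cite{Ku}, which builds on Dimitrov, Gao and Habegger \cite{DGH}; see also Yuan \cite{Y2}.

The theorem also gives information on ordinary Weierstrass points in unbounded genus. In \cite{ABQ}, the gaps at a totally ramified place of a Kummer extension of $K(x)$ are expressed by sums of fractional parts. Over a base of genus $\gamma\geq2$ the gaps depend on the position of the branch points. We show that, outside a set of places whose size is bounded in terms of $\gamma$ and the degree, the same description holds up to one binary choice in each nonzero residue class.

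Theorem \ref{main} follows from a uniform bound, Theorem \ref{abelian}, for the number of points $P$ of a curve in an abelian variety such that $nP$ lies in a given subvariety. Such intersections were studied in tori by Amoroso, Masser and Zannier \cite{AMZ}, and for two curves in an abelian variety by Barroero, Dill and K\"uhne \cite{BDK}. In one fixed abelian variety they fall under the Zilber--Pink conjecture, which is proved in the recent preprint \cite{OAI}. Uniformity in the abelian variety belongs instead to Pink's conjecture for abelian schemes (see \cite{BCGT}). We know of no published proof of that conjecture, although an announcement is reported in \cite{ZP}. We use no case of either conjecture.

The outline of the proof, an auxiliary section followed by a zero estimate, is Thue's method as in \cite{AMZ} and \cite{Fa}. The auxiliary section comes from a lower bound for a height, Theorem \ref{height}. For this we borrow the use of the arithmetic Hodge index theorem from \cite{Zh}, \cite{Wi} and \cite{Y2}, and the use of the Betti form from \cite{DGH} and \cite{YZ2}. The main difficulty is that the zero estimate leads to subvarieties whose heights may grow like $n^2$, so that known height inequalities say nothing about them. Lemma \ref{form}(ii) eliminates these heights. Our argument does not give an explicit value of $c(g)$.

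Section 2 fixes the notation and lists the results that we quote. The height inequality is proved in Section 3, and the main theorem in Section 4. In Section 5 we count Weierstrass points, and in Section 6 we treat Kummer extensions.

\section{Notations and Preliminaries}

The weights of a divisor $D$ with $r=\ell(D)\geq 1$ satisfy (see \cite{SV})
\begin{equation}\label{total}
\sum_P\wt_D(P)=r\big(\deg D+(r-1)(g-1)\big).
\end{equation}
If $\deg D\geq 2g-1$, the right side equals $gr^2$.

Let $\cM$ be the moduli space over $\Qb$ of principally polarized abelian varieties of dimension $g$ with level $3$ structure. The universal family carries a symmetric rigidified line bundle $\Theta$ inducing four times the polarization. We cover $\cM$ by finitely many affine open sets over which $\Theta$ embeds the family in $\P^{4^g-1}$. In this way we regard each member $A$ as embedded, with homogeneous coordinates $\vartheta_0,\vartheta_1,\dots$.

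Subvarieties are closed and irreducible, and their degrees refer to $\Theta$. Their tangent spaces are viewed in $\Lie A$. A subvariety has finite stabilizer if and only if no nonzero vector is tangent to it at all smooth points. A curve $C\subset A$ is {\em generating} if $C-C$ generates $A$, that is, if its tangent lines span $\Lie A$. A generating curve is {\em centered} if some ordinary Weierstrass point of its normalization maps to $0$. Each generating curve has a finite nonzero number of centered translates.

In Sections 2 to 4 we fix an integer $\delta$. A quantity is {\em bounded} if it is bounded in terms of $g$ and $\delta$, and the symbols $\ll$ and $\gg$ refer to such constants. Unless otherwise stated, varieties are defined over $\Qb$.

We write $\hW$ for the absolute logarithmic Weil height, and $\sum_v$ for a sum over the places of a sufficiently large number field, with the weights that occur in $\hW$. For a subvariety $V\subset A$ we put
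$$h(A)=1+\hW(\text{moduli point of }A),\qquad h(V)=h(A)+\hW(\text{Chow form of }V).$$
We use adelic line bundles with rational coefficients, written additively \cite{Zh,YZ2}. We write $\ol L\leq\ol M$ when $\ol M-\ol L$ is nef. Intersection numbers of nef bundles are non-negative, and hence monotone for this order. The bundle $\ol\Theta$ carries the canonical metrics, and $\ol\cO(1)$ the metrics $\|\vartheta_i\|_v=|\vartheta_i|_v/\max_j|\vartheta_j|_v$. Both are nef. For a real function $f$ on the complex points, $\ol\cO(f)$ is the trivial bundle with $\|1\|=e^{-f}$ at the infinite places.

\begin{remark}\label{facts} The following facts are standard.
\begin{enumerate}
\item[(i)] Let $\Gamma$ be a constructible subset of a product of two projective spaces. Then $\hW(y)=O_\Gamma(1+\hW(x))$ for all $(x,y)\in\Gamma$ such that the fibre of $\Gamma$ over $x$ is finite.
\item[(ii)] On $A$, the logarithms of the metrics of $\ol\Theta$ and $\ol\cO(1)$ differ by functions $\phi_v$ with $\sum_v\sup|\phi_v|\ll h(A)$. This is the telescoping argument of Silverman and Tate \cite{Si}. Hence, if $V$ has bounded degree and dimension $d$, every product of $d+1$ factors $\ol\Theta$ or $\ol\cO(1)$ on $V$ is $\ll h(V)$, and $h(V)\ll h(A)+\ol\Theta^{\,d+1}\cdot V$.
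\item[(iii)] (Eisenstein, cf.\ \cite[\S 11.4]{BG}.) Let a variety, a smooth point on it, local parameters $z$ and a function $f$ regular at the point vary in a fixed algebraic family. For a member of height $H$, the expansion $f=\sum a_Iz^I$ satisfies $|a_I|_v\leq R_v^{|I|}$ for $I\neq0$, where $R_v\geq1$, almost all $R_v$ equal $1$, and $\sum_v\log R_v=O(1+H)$.
\end{enumerate}
\end{remark}

We quote three theorems. The two parts of the first are in \cite{Y1}, \cite[\S5.2]{YZ2} and in \cite{YZ1}, respectively.

\begin{theorem}[Yuan, Yuan--Zhang]\label{proj}
Let $X$ be a projective variety of dimension $d\geq1$.
\begin{enumerate}
\item[(i)] If $\ol L,\ol M$ are nef and $\ol L^{d+1}>(d+1)\ol L^d\ol M$, then a positive multiple of $\ol L-\ol M$ has a nonzero section of supremum norm at most $1$ at every place.
\item[(ii)] Let $X$ be normal, and let $\ol L_1,\dots,\ol L_{d-1}$ be nef with every $L_i$ big. If $\ol M$ is integrable and $ML_1\cdots L_{d-1}=0$, then $\ol M^2\ol L_1\cdots\ol L_{d-1}\leq0$.
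\end{enumerate}
\end{theorem}

The second collects results of \cite[Chapters 4--6]{YZ2}. A tilde denotes the geometric part of an adelic line bundle on a quasi-projective variety.

\begin{theorem}[Yuan--Zhang]\label{family}
Let $T$ be a smooth quasi-projective variety of dimension $d\geq 1$ with a morphism to $\cM$.
\begin{enumerate}
\item[(i)] The bundles $\ol\Theta$ on the fibres come from a nef adelic line bundle on the induced abelian scheme over $T$.
\item[(ii)] For a flat projective family over $T$, the Deligne pairing of nef adelic line bundles is nef. Its height at a point is the arithmetic intersection number on the fibre. For smooth families and metrics, its curvature is the fibre integral of the product of the curvatures.
\item[(iii)] Let $\ol\Lambda,\ol H$ be nef on $T$. Then $\widetilde\Lambda^d\geq\int_{T(\C)}c_1(\ol\Lambda)^d$. If $\widetilde\Lambda^d>d\,\widetilde\Lambda^{d-1}\widetilde H$, then $h_{\ol\Lambda}\geq h_{\ol H}-O(1)$ on a dense open subset.
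\end{enumerate}
\end{theorem}

The third is due to Bombieri \cite{Bo}; see \cite[Theorem 4.4.4]{Ho}.

\begin{theorem}[H\"ormander--Bombieri]\label{L2}
If $\psi\not\equiv-\infty$ is plurisubharmonic on $\C^d$, there is an entire function $B\neq0$ with $\int|B|^2e^{-\psi}(1+|z|^2)^{-3d}<\infty$.
\end{theorem}

\section{A height inequality}

The aim of this section is Theorem \ref{height}. We start with some facts on sums of subvarieties. The argument for (ii) is taken from \cite{De}.

\begin{lemma}\label{sums}
Let $C$ be a generating curve, and let $V,Z$ be proper subvarieties of $A$, all defined over $\C$.
\begin{enumerate}
\item[(i)] We have $\dim(C+Z)=\dim Z+1$. If $Z$ has finite stabilizer and $C+Z\neq A$, then $C+Z$ has finite stabilizer.
\item[(ii)] If $Y=V+Z$ has finite stabilizer, then $\dim Y=\dim V+\dim Z$, and $V$ is a component of $\{x:x+Z\subset Y\}$.
\item[(iii)] If $g\geq3$, the surface $C-C$ determines $C$ up to translation and finitely many choices.
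\end{enumerate}
\end{lemma}
\begin{proof}
(i) If $\dim(C+Z)=\dim Z$, then $C-C$ stabilizes $Z$, which forces $Z=A$. Now let an abelian subvariety $B$ stabilize $C+Z\neq A$. By the first assertion, applied in $A/B$, the image of $Z$ has dimension $\dim Z-\dim B$. Hence $Z+B=Z$.

(ii) Suppose that $\dim Y<\dim V+\dim Z$. For a smooth point $y\in Y$, choose a curve $\Gamma\subset V\cap(y-Z)$. If $x\in\Gamma$, then $V+y-x$ lies in $Y$ and passes through $y$, so $T_x\Gamma\subset T_yY$. Thus the Lie algebra of the abelian subvariety generated by $\Gamma-\Gamma$ lies in $T_yY$. There are only countably many abelian subvarieties, so one of them occurs for a dense set of $y$. It stabilizes $Y$, a contradiction. For the last assertion, apply this dimension formula to a component containing $V$.

(iii) By (i), the surface $S=C-C$ has finite stabilizer. So each line in $\Lie A$ is tangent to the smooth locus of $S$ along only finitely many curves. The lines in the tangent cone of $S$ at $0$ form a family of dimension one. The corresponding curves therefore form an algebraic family $\mathcal F$ of dimension at most one, which depends only on $S$. For general $P\in C$, the line $T_PC$ lies in this cone and is tangent to $S$ along $C-P$. Hence the translates $C-P$ fill a dense subset of one of the finitely many components of $\mathcal F$. Two curves giving the same component are translates of each other.
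\end{proof}

Let $V_1,\dots,V_k$ be subvarieties of $A$, with $k\leq3$, of dimensions $d_i$, and put $e=\sum d_i$. For $a\in\Z^k$, let $\ol L_a$ be the pull-back of $\ol\Theta$ to $\prod V_i$ by $(x_i)\mapsto\sum a_ix_i$. By the theorem of the cube, $\ol L_a$ is quadratic in $a$. So it is defined and nef for all $a\in\Q^k$, and the parallelogram law gives
\begin{equation}\label{para}
\ol L_{a+b}\leq 2\ol L_a+2\ol L_b.
\end{equation}
We also use that, for bundles $\ol N_i$ on varieties of dimensions $d_i$,
\begin{equation}\label{box}
(\ol N_1\boxplus\ol N_2)^{d_1+d_2+1}=\tbinom{d_1+d_2+1}{d_2}\ol N_1^{d_1+1}N_2^{d_2}+\tbinom{d_1+d_2+1}{d_1}N_1^{d_1}\ol N_2^{d_2+1}.
\end{equation}
In the rest of this section all given subvarieties have bounded degree, and $n$ is a nonzero integer.

\begin{lemma}\label{form}
\begin{enumerate}
\item[(i)] There is a positive semidefinite quadratic form $q=q_{V_1,\dots,V_k}$ such that
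$$\ol L_a^{\,e+1}=q(a)\prod a_i^{2d_i}\qquad\text{and}\qquad q(a)\ll\sum a_i^2\,h(V_i).$$
\item[(ii)] If $C$ is generating and $W$ has codimension at least $3$, then
$$n^2q_{C-C,W}(1,0)\ll q_{C,W}(n,-1).$$
\end{enumerate}
\end{lemma}
\begin{proof}
(i) The number $\ol L_a^{\,e+1}$ is a homogeneous polynomial of degree $2e+2$ in $a$. By (\ref{para}) and (\ref{box}),
$$0\leq\ol L_a^{\,e+1}\ll\prod a_i^{2d_i}\cdot\sum a_i^2h(V_i).$$
So the polynomial is divisible by $\prod a_i^{2d_i}$, and the quotient has the stated properties.

(ii) Put $q=q_{C,W}$ and $q'=q_{C,C,W}$. By (\ref{para}) we have $\ol L_{(n,\epsilon,-1)}\leq2\ol L_{(n,0,-1)}+2\ol L_{(0,\epsilon,0)}$, and then (\ref{box}) gives
$$n^2\epsilon^2q'(n,\epsilon,-1)\ll n^2\epsilon^2q(n,-1)+n^2\epsilon^4h(C).$$
Dividing by $n^2\epsilon^2$ and letting $\epsilon\to0$, we get $q'(n,0,-1)\ll q(n,-1)$. By symmetry the same bound holds for $q'(0,n,-1)$. As $q'$ is positive semidefinite, it also holds for the difference $(n,-n,0)$ of these two vectors. Finally, $q'(1,-1,0)$ is $q_{C-C,W}(1,0)$ multiplied by the degree of $C\times C\to C-C$.
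\end{proof}

The next lemma gives a lower bound that does not involve heights.

\begin{lemma}\label{arch}
If $C$ is generating, and $W$ has finite stabilizer and codimension at least $2$, then $q_{C,W}(n,-1)\gg n^2$.
\end{lemma}
\begin{proof}
Let $X$ be the normalization of $C\times W$, of dimension $e<g$. Put $\varphi(P,Q)=nP-Q$, $\ol L=\varphi^*\ol\Theta$ and $q=q_{C,W}(n,-1)$.

We first work at one complex embedding. The invariant form $\omega=c_1(\ol\Theta)$ gives a Hermitian product on $\Lie A$. For a subvariety $V$ of dimension $d$, let $\Pi_V(x)$ be the orthogonal projector onto $T_xV$, and put $\alpha_V=\int_V\Pi_V\,\omega^d$. Then
$$\alpha_V\xi=d\int_V dz\wedge\iota_\xi\omega\wedge\omega^{d-1}\qquad(\xi\in\Lie A),$$
so $\alpha_V$ preserves the period lattice. By hypothesis, the operators $\alpha_C$ and $\beta=\deg W-\alpha_W$ are positive definite. Their eigenvalues are bounded and their real determinants are integers. Hence their eigenvalues are $\gg1$.

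We have
$$\varphi^*\omega^e=e\,n^2\tr\big((1-\Pi_W(Q))\Pi_C(P)\big)\;\omega|_C\wedge\omega^{e-1}|_W.$$
Thus $n^2\ll L^e\ll n^2$. Let $\mu$ be the probability measure proportional to $\varphi^*\omega^e$. Its image on $C$ has density proportional to $\tr(\beta\,\Pi_C(P))$, and therefore $\gg1$, with respect to $\omega|_C$. So the eigenvalues of $\int\Pi_C\,d\mu$ are $\gg1$.

For general $x=(P,Q)$, let $\Pi(x)$ be the projector onto $T_PC+T_QW$, and put $\Xi(P)=\Pi_C(P)-\int\Pi_C\,d\mu$. Since $\tr(\Pi\,\Pi_C)=1$ and $\tr(1-\Pi)=g-e\geq1$,
$$\int\tr(\Pi\,\Xi)\,d\mu=\tr\Big(\int(1-\Pi)\,d\mu\cdot\int\Pi_C\,d\mu\Big)\gg1.$$
On $X\times X$ define $f=\tr\big(\Xi(P_1)\Xi(P_2)\big)$. It comes from a smooth function on the square of the normalization of $C$, and $\iint f\,d\mu\,d\mu=0$. The functional $M\otimes M'\mapsto\tr(MM')$ has Hilbert--Schmidt norm $g$, and so
\begin{equation}\label{variance}
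\iint f\,\tr\big(\Pi(x_1)\Pi(x_2)\big)\,d\mu\,d\mu=\Big\|\int\Pi\otimes\Xi\,d\mu\Big\|^2\gg1.
\end{equation}

On $X\times X$, which has dimension $d=2e$, consider
$$\ol S=\ol L\boxplus\ol L,\qquad \ol\cP=(\varphi_1+\varphi_2)^*\ol\Theta-\ol S.$$
The bundles $\ol S\pm\ol\cP$ are nef. In orthonormal bases of the two tangent spaces, $c_1(\ol S)$ is the identity matrix. The matrix of $c_1(\ol\cP)$ has zero diagonal blocks, and its upper block has squared norm $\tr(\Pi(x_1)\Pi(x_2))$. Expanding $\det(1+t\,c_1(\ol\cP))$ to second order, we find
\begin{equation}\label{second}
\begin{aligned}
c_1(\ol\cP)\,c_1(\ol S)^{d-1}&=0,\\
\tbinom d2\,c_1(\ol\cP)^2c_1(\ol S)^{d-2}&=-\tr\big(\Pi(x_1)\Pi(x_2)\big)\,c_1(\ol S)^d.
\end{aligned}
\end{equation}
Put $\kappa=\cP^2S^{d-2}/S^d\in[-1,0]$ and $\ol M=2\ol\cP-\kappa\ol S$. Then $M(2S+\cP)S^{d-2}=0$. Define $f$ as above at every complex embedding. By Theorem \ref{proj}(ii), the pairing
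$$\langle\ol M_1,\ol M_2\rangle=\ol M_1\ol M_2\,(2\ol S+\ol\cP)\,\ol S^{d-2}$$
is negative semidefinite on the span of $\ol M$ and $\ol\cO(f)$. We estimate its three values.

Since $S^d\gg n^4$, the relations (\ref{variance}) and (\ref{second}) give $|\langle\ol M,\ol\cO(f)\rangle|\gg n^4$. Writing all factors in terms of $\ol S\pm\ol\cP$, we get
$$|\langle\ol M,\ol M\rangle|\ll\ol S^{d+1}\ll\ol L^{e+1}L^e\ll n^4q.$$
Finally, $|\langle\ol\cO(f),\ol\cO(f)\rangle|$ is bounded by a constant times the average over the embeddings of $\int i\,\partial f\wedge\bar\partial f\wedge c_1(\ol S)^{d-1}$. Here $\varphi^*\omega\leq2n^2\omega|_C+2\omega|_W$, and $\partial f$ involves only the two curve factors. So this integral is $\ll n^2\int_C\|d\Pi_C\|^2$. The last integral is a constant times the degree of the Gauss map of $C$, which is bounded because the genus of $C$ is. The Cauchy--Schwarz inequality now gives $n^8\ll n^4q\cdot n^2$.
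\end{proof}

Next we let the subvarieties move. Let $\cV,\cZ$ be flat families in an abelian scheme over $T$, with integral general fibres of dimensions $u,w$. For rational $b\neq0$, the Deligne pairing along $\cV\times_T\cZ\to T$ gives a nef bundle
$$\ol\Lambda_b=b^{-2w}\big\langle\ol L_{(1,b)}^{\,u+w+1}\big\rangle,\qquad\text{with}\qquad h_{\ol\Lambda_b}(t)=q_{V_t,Z_t}(1,b).$$
The relations (\ref{para}) and (\ref{box}) hold in families, and they give
\begin{equation}\label{dominate}
\ol\Lambda_b\leq\ol N_\cV+b^2\,\ol N_\cZ,
\end{equation}
where $\ol N_\cV$ and $\ol N_\cZ$ are fixed positive multiples of $\langle\ol\Theta^{\,u+1}\rangle_{\cV/T}$ and $\langle\ol\Theta^{\,w+1}\rangle_{\cZ/T}$.

\begin{lemma}\label{move}
Let $A$ and $V$ be fixed, and let $Z_x,Z_y$ be integral fibres of a flat family in $A$ over a smooth projective curve $T$. Then $q_{V,Z_y}(1,0)\leq2\,q_{V,Z_x}(1,0)$.
\end{lemma}
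\begin{proof}
For large $k$ there is a function $f$ on $T$ with divisor $E+ky-2kx$, where $E\geq0$. The height of this divisor with respect to $\ol\Lambda_b$ is $\sum_v\int\log|f|_v\,c_1(\ol\Lambda_b)_v$ (see \cite{CLT}). As $V$ is constant, $\ol N_\cV$ has no curvature. So (\ref{dominate}) gives $0\leq c_1(\ol\Lambda_b)_v\leq b^2c_1(\ol N_\cZ)_v$, and this height is $O(b^2)$. The height of $E$ is non-negative. Hence
$$q_{V,Z_y}(1,b)\leq2\,q_{V,Z_x}(1,b)+O(b^2),$$
and we let $b\to0$.
\end{proof}

\begin{lemma}\label{large}
Let $V$ be $C$ or $C-C$, where $C$ is generating. If $Z$ has finite stabilizer and $\dim V+\dim Z<g$, then
$$h(V)\ll q_{V,Z}(1,0)+1.$$
\end{lemma}
\begin{proof}
Otherwise there are triples $(A_j,V_j,Z_j)$ for which the ratio of the left side to the right side tends to infinity. After passing to a subsequence, they are generic in a closed irreducible subset $S$ of a product of two relative Hilbert schemes over $\cM$. Here generic means that each proper closed subset contains only finitely many terms. The hypotheses of the lemma hold on a dense open subset $S^\circ$. Forgetting $Z$ gives a projective morphism from $S$ onto a variety $S_0$.

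Choose a point of $S^\circ$ on each component of the geometric generic fibre of $S\to S_0$, and spread these points out. Two points on a component of a fibre are joined by an irreducible curve. So, by Lemma \ref{move}, we may replace each $Z_j$ by one of the chosen points. After passing to a subsequence again, the triples are generic in a smooth variety $T$ on which the hypotheses hold and $t\mapsto(A_t,V_t)$ has finite fibres. Let $\ol H$ be a nef adelic bundle given by a projective embedding of $T$. By Remark \ref{facts}(i), $1+h_{\ol H}(t)$ is comparable with $h(V_t)$, and $h(Z_t)=O(1+h_{\ol H}(t))$. The heights are unbounded, so $d=\dim T\geq1$. After shrinking $T$, the map $T\to\cM$ has constant rank and both families have simultaneous resolutions, on which we form $\ol\Lambda_b$.

We compute the curvature of $\ol\Lambda_b$. Locally $A_t=\C^g/(\Z^g+\tau(t)\Z^g)$. The curvature of $\ol\Theta$ is the Betti form \cite[\S2]{DGH}, which is the squared norm of the vector-valued form
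$$\nabla z=dz-d\tau\,(\im\tau)^{-1}\im z.$$
So the curvature of $\ol L_{(1,b)}$ is $|\nabla z+b\nabla z'|^2$, where $z(t,p)$ and $z'(t,p')$ are holomorphic local parametrizations of $V_t$ and $Z_t$. Let $\Psi(p,p')$ be the exterior product of all the vectors $\partial z/\partial p_i$ and $\partial z'/\partial p'_i$. By Lemma \ref{sums}(i), it generically represents the tangent space of $V_t+Z_t$, and this variety has finite stabilizer. For a tangent vector $\xi$ of $T$, Theorem \ref{family}(ii) gives, up to a fixed positive factor,
$$c_1(\ol\Lambda_b)(\xi)=\int_{V_t\times Z_t}\big|(\nabla_\xi z+b\nabla_\xi z')\wedge\Psi\big|^2.$$
As $b\to0$, this converges locally uniformly to $\omega_0(\xi)=\int|\nabla_\xi z\wedge\Psi|^2$. We claim that $\omega_0$ is positive definite at some point.

Suppose that $\omega_0(\xi)=0$. Write $\nabla_\xi z=a(p)+M\,\ol{z(p)}$, where $a$ is holomorphic and $M=\frac1{2i}(\xi\tau)(\im\tau)^{-1}$. In the identity $\nabla_\xi z\wedge\Psi=0$ we may treat $p$ and $\bar p$ as independent variables. It follows that
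$$M\,\ol{\big(z(p_1)-z(p_2)\big)}\wedge\Psi(p,p')=0\qquad\text{for all }p_1,p_2,p,p'.$$
The differences $z(p_1)-z(p_2)$ span $\C^g$. So the image of $M$ is everywhere tangent to $V_t+Z_t$, and hence $M=0$. Thus $\xi$ is tangent to a fibre of $T\to\cM$.

Let $T_0$ be a component of such a fibre, so that $A$ is constant on $T_0$. Fix one member $Z_0$ over $T_0$. For fixed $p$, the integrand of $\omega_0$ is the restriction to $Z_t$ of an invariant form. Therefore $\omega_0|_{T_0}$ does not change if we replace every $Z_t$ by the homologous cycle $Z_0$. Then $\omega_0(\xi)=0$ says that the normal derivative of the family $V_t+Z_0$ in the direction $\xi$ vanishes. By Lemma \ref{sums}(ii), the map $t\mapsto V_t+Z_0$ has finite fibres. So at a general point of $T_0$ the induced map to the Hilbert scheme has injective differential, and $\xi=0$. This proves the claim.

By Theorem \ref{family}(iii), $\widetilde\Lambda_b^d$ has a positive lower bound for all small $b$. By (\ref{dominate}), $\widetilde\Lambda_b^{d-1}\widetilde H$ has an upper bound. Hence there is $c>0$, independent of $b$, such that for each small $b$
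$$q_{V_t,Z_t}(1,b)\geq c\,h_{\ol H}(t)-O_b(1)$$
on a dense open subset of $T$. On the other hand, Lemma \ref{form}(i) gives
$$q_{V_t,Z_t}(1,b)\leq2\,q_{V_t,Z_t}(1,0)+O\big(b^2(1+h_{\ol H}(t))\big).$$
For one sufficiently small $b$, these inequalities contradict the choice of the sequence.
\end{proof}

We call a pair $(C,W)$ of subvarieties of $A$ {\em admissible} if $C$ is a generating curve, both degrees are at most $\delta$, and one of the following holds:
\begin{enumerate}
\item[(a)] $W$ has codimension at least $3$;
\item[(b)] $W$ is a translate of the sum of $g-2$ copies of $C$ (a point, if $g=2$).
\end{enumerate}
In case (b), Lemma \ref{sums}(i) shows that $W$ has codimension $2$ and finite stabilizer.

\begin{theorem}\label{height}
Let $(C,W)$ be admissible, with $C$ centered and $W$ of finite stabilizer. If $|n|$ exceeds a bounded constant, then
$$n^2h(C)+h(W)\ll q_{C,W}(n,-1).$$
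\end{theorem}
\begin{proof}
Put $q=q_{C,W}(n,-1)$, so that $n^2\ll q$ by Lemma \ref{arch}. We first show that $n^2h(C)\ll q$.

In case (a), Lemma \ref{sums}(iii) and Remark \ref{facts}(i) give $h(C)\ll h(C-C)$. By Lemmas \ref{large} and \ref{form}(ii),
$$n^2h(C-C)\ll n^2q_{C-C,W}(1,0)+n^2\ll q.$$

In case (b), write $W=Z+na$, where $Z$ is the sum of $g-2$ copies of $C$, and put $C'=C-a$. Then $q=q_{C',Z}(n,-1)$, and Remark \ref{facts}(i) gives $h(Z)\ll h(C)\ll h(C')$. By Lemmas \ref{large} and \ref{form}(i),
$$n^2h(C)\ll q_{C',Z}(n,0)+n^2\ll q+q_{C',Z}(0,1)\ll q+h(C).$$
For large $|n|$ the last term is absorbed by the left side.

It remains to bound $h(W)$. By Lemma \ref{sums}, the varieties $C$ and $C-W$ determine $W$ up to finitely many choices. So Remark \ref{facts} gives
$$h(W)\ll h(C)+h(C-W)\ll h(C)+q_{C,W}(1,-1).$$
Finally, $q_{C,W}(1,-1)\leq2q+2(n-1)^2q_{C,W}(1,0)\ll q+n^2h(C)\ll q$.
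\end{proof}

\section{Main result}

In this section we prove Theorems \ref{abelian} and \ref{main}. Let $x$ be one variable and $y=(y_1,\dots,y_w)$. The {\em index} of a function at a point $(x_0,y_0)$ is the least value of $i/n^2+|J|$ over the monomials $(x-x_0)^i(y-y_0)^J$ that occur in its Taylor expansion. We begin with a zero estimate.

\begin{lemma}\label{zero}
Given $w$ and $\Delta,\sigma>0$, there is a constant $c$ with the following property. Let $|n|>c$ and $k\geq1$, and let $G(x,y)\neq0$ be a complex polynomial of degree at most $\Delta kn^2$ in $x$ and $\Delta k$ in $y$. Suppose that $G$ has index at least $\sigma k$ at points $(x_\nu,y_\nu)$ with distinct $x_\nu$. Then there is a polynomial $b\neq0$ of degree at most $c$ such that $b(y_\nu)=0$ for all but at most $c$ values of $\nu$.
\end{lemma}
\begin{proof}
Apply Theorem \ref{L2} with $\psi=\frac{2(w+1)}{\sigma k}\log|G|$. Monomials are orthogonal for every weight that depends only on the absolute values of the coordinates. Comparing $e^{-\psi}$ with such a weight at infinity, we see that $B$ is a polynomial of degree at most $c_1n^2$ in $x$ and $c_1$ in $y$, where $c_1=c_1(w,\Delta,\sigma)$.

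Move $(x_\nu,y_\nu)$ to the origin. Near it, $|G|$ is at most a constant times $\max(|x|^{n^2},|y|)^{\sigma k}$. So if the monomial $x^i$ occurs in $B$, the function
$$|x|^{2i}\max(|x|^{n^2},|y|)^{-2(w+1)}$$
is locally integrable. Integrating over $|y|\leq|x|^{n^2}$, we find that $i\geq n^2$. Thus $B(x,y_\nu)$ vanishes at $x_\nu$ to order at least $n^2$.

Write $B=\sum_{l=1}^ma_l(x)b_l(y)$, with linearly independent $a_l$, nonzero $b_l$ of degree at most $c_1$, and $m\leq(c_1+1)^w$. The Wronskian of the $a_l$ is nonzero and has degree at most $mc_1n^2$. If $b_1(y_\nu)\neq0$, it vanishes at $x_\nu$ to order at least $n^2-m$. When $n^2\geq2m$, this happens for at most $2mc_1$ values of $\nu$. So we take $b=b_1$.
\end{proof}

Let $C$ and $W$ be as in Theorem \ref{height}, and put $w=\dim W$. After a linear change of coordinates with bounded integer coefficients, we may assume that $\vartheta_0(0)\neq0$ and that
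$$(\vartheta_0:\vartheta_1):C\to\P^1,\qquad(\vartheta_0:\dots:\vartheta_w):W\to\P^w$$
have no base points, and hence are finite. Let $x$ and $y$ be the affine coordinates on the two targets. Call $(P,Q)\in C\times W$ {\em regular} if $\vartheta_0$ does not vanish at $P$ or $Q$ and both maps are \'etale there.

\begin{lemma}\label{section}
If $|n|$ exceeds a bounded constant, then for some $k\geq1$ there is a nonzero section of $\cO(2kn^2,2k)$ on $C\times W$ whose index at every regular point $(P,Q)$ with $Q=nP$ is $\gg k$.
\end{lemma}
\begin{proof}
Put $e=w+1$, $\varphi(P,Q)=nP-Q$, $\ol L=\varphi^*\ol\Theta$, and
$$H=n^2h(C)+h(W),\qquad\ol M=\ol\cO(n^2,1)+\ol\cO(5H).$$
Theorem \ref{height} gives $\ol L^{e+1}\gg n^2H$, while (\ref{para}) and Remark \ref{facts}(ii) give $\ol L^e\ol M\ll n^2H$. By Theorem \ref{proj}(i), there are a positive rational number $\eta\gg1$ and a nonzero section $s$ of some multiple $k(\ol L-\eta\ol M)$, with $k\eta\in\Z$, whose norm is at most $1$ at all places. The bundle
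$$\cO(2kn^2,2k)-k(L-\eta M)=kL_{(n,1)}+k\eta M$$
is globally generated. So it suffices to bound the index of $s$ from below.

Fix a regular point $(P,Q)$ with $\varphi(P,Q)=0$, and move the origin of $(x,y)$ to it. Let $\vartheta$ be the multiple of $\vartheta_0$ that agrees with the rigidification at $0$. Near $(P,Q)$ we write
$$s=f(x,y)\cdot\varphi^*\vartheta^{\,k}\otimes\big(\vartheta_0^{-\eta kn^2}\boxtimes\vartheta_0^{-\eta k}\big).$$
Let $a\,x^iy^J$ be a nonzero term of $f$ that realizes the index. We estimate $a$ at every place.

Choose local parameters $z$ of $A$ at $0$ among the affine coordinates. Apply Remark \ref{facts}(iii) to the affine coordinates, the group law, the inverse, and the function $u=[2]^*\vartheta/\vartheta^4$, which satisfies $u(0)=1$. This gives numbers $R_v$ with $\sum_v\log R_v\ll h(A)$. For finite $v$, the ball $|z|_v<R_v^{-3}$ is a subgroup $U_v$ of $A(\C_v)$, on which $|u|_v=1$ and the affine coordinates are bounded. The function $\log\|\vartheta\|_v$ is therefore bounded on $U_v$, and duplication multiplies it by $4$. Hence $\|\vartheta\|_v=1$ on $U_v$.

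Next apply Remark \ref{facts}(iii) to the local parametrizations $P(x)$ of $C$ and $Q(y)$ of $W$, and to the functions $z(P(x)-P)$ and $z(Q(y)-Q)$. We obtain radii $r_v,r'_v\leq1$ with
\begin{equation}\label{radii}
\sum_v\log(1/r_v)\ll h(C)+\hW(P),\qquad\sum_v\log(1/r'_v)\ll h(W)+\hW(Q),
\end{equation}
and with the following properties on the polydisc $|x|_v<r_v$, $|y|_v<r'_v$. The parametrizations converge, and their affine coordinates move by less than $1$. For finite $v$, the points $P(x)-P$ and $Q(y)-Q$ lie in $U_v$, and so does $\varphi(P(x),Q(y))$.

Put $m_v=n^2\log^+|P|_v+\log^+|Q|_v$, where $|\cdot|_v$ is the maximum norm of the affine coordinates. For finite $v$, the bound $\|s\|_v\leq1$ gives
$$\log|f|_v\leq-\eta k\,m_v$$
on the polydisc.

Now let $v$ be infinite. Lift $P(x)-P$ and $Q(y)-Q$ to maps $\zeta(x),\zeta'(y)$ into $\Lie A$ that vanish at the origin. The disc is embedded in $C$, so its area is at most $\deg C$. Hence $|\zeta(x)|\ll\rho$ for $|x|\leq\rho r_v$ and $\rho\leq1/2$. The same argument on each line through the origin gives $|\zeta'(y)|\ll1$ for $|y|\leq r'_v/2$. On $\Lie A$, the pull-back of $\ol\Theta$ has a holomorphic frame of norm $\exp(-\frac\pi2|\zeta|^2)$ which agrees with $\vartheta$ at $0$. Using this frame instead of $\vartheta$ multiplies $f$ by a unit with constant term $1$, and so does not change $a$. On the smaller polydisc, the new function $f_v$ satisfies
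$$\log|f_v|\leq-\eta k\,m_v-5\eta kH+2\eta kn^2+c_2k(n^2\rho^2+1),$$
with $c_2$ bounded. Fix $\rho\gg1$ with $c_2\rho^2\leq\eta$, and assume that $\eta n^2\geq c_2$. Since $H\geq n^2$, we get $\log|f_v|\leq-\eta k(m_v+H)$.

Apply Cauchy's inequality at each place, and then the product formula to $a$. With (\ref{radii}) we obtain
$$k\Big(n^2\big(h(C)+\hW(P)\big)+h(W)+\hW(Q)\Big)\ll i\big(h(C)+\hW(P)\big)+|J|\big(h(W)+\hW(Q)\big).$$
Therefore $i/n^2+|J|\gg k$.
\end{proof}

\begin{theorem}\label{abelian}
There is a constant $c=c(g,\delta)$ with the following property. Let $A$ be a principally polarized abelian variety of dimension $g$ over an algebraically closed field of characteristic zero, and let $(C,W)$ be admissible. Then, for every integer $n$ with $|n|>c$,
$$\#\{P\in C:\ nP\in W\}\leq c.$$
\end{theorem}
\begin{proof}
For given $n$ and $c$, the triples $(A,C,W)$ that violate the bound form a constructible set defined over $\Qb$. So we may work over $\Qb$. We use induction on $g$ and then on $\dim W$, for all $\delta$ at once. Replacing $(C,W)$ by $(C-a,W-na)$, we may assume that $C$ is centered.

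Suppose first that the stabilizer of $W$ has identity component $B\neq0$. Then we are in case (a). The degree of $B$ is bounded, since $B$ is a component of an intersection of translates of $W$. Compose the norm endomorphism of the complement of $B$ with an isogeny onto a principally polarized variety (see \cite[Chapters 4 and 5]{BL}). This gives a surjection $p:A\to A'$ whose kernel has identity component $B$, and such that $c_3\Theta-p^*\Theta'$ is nef for a bounded $c_3$. So $p(C)$, $p(W)$ and the map $C\to p(C)$ have bounded degree. The curve $p(C)$ is generating, and $p(W)$ has the same codimension as $W$. The result follows by induction on $g$.

Suppose now that $W$ has finite stabilizer. Every proper subvariety of $W$ has codimension at least $3$. By induction, a proper closed subset of $W$ of bounded degree therefore contains $nP$ for only boundedly many $P\in C$. In particular, $(P,nP)$ is regular for all but boundedly many solutions $P$.

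Take the section given by Lemma \ref{section}, and let $G(x,y)$ be its norm under the finite map $C\times W\to\P^1\times\P^w$. Its degrees in $x$ and $y$ are $\ll kn^2$ and $\ll k$. At a regular point the section divides $G$ locally. So $G$ has index $\gg k$ at the image of every regular point $(P,nP)$. Each value of $x$ is taken by at most $\delta$ points of $C$; we keep one regular solution for each value that occurs. By Lemma \ref{zero}, all but boundedly many of these satisfy $b(y(nP))=0$, for a nonzero polynomial $b$ of bounded degree. These conditions on $b$ are linear over $\Qb$, so we may take $b$ with algebraic coefficients. Its zeros lie in a proper closed subset of $W$ of bounded degree, and the induction hypothesis finishes the proof.
\end{proof}

\begin{theorem}\label{main}
For every $g\geq2$ there is a constant $c(g)$ with the following property. If $F$ is a function field of genus $g$ over an algebraically closed field of characteristic zero, and $D$ is a divisor of $F$ with $\ell(D)\geq1$, then
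$$\#\{P:\ \wt_D(P)\geq2\}\leq c(g).$$
\end{theorem}
\begin{proof}
If $\deg D$ is bounded in terms of $g$, this follows from (\ref{total}). So let $\deg D$ be large, and put $r=\ell(D)=\deg D-g+1$. The numbers $j_i-i$ do not decrease. Hence $\wt_D(P)\geq2$ implies $j_{r-1}\geq r+1$ or $j_{r-2}\geq r-1$.

In the first case $\ell(D-(r+1)P)\geq1$. In the second case $\ell(D-(r-1)P)\geq2$, and Riemann--Roch gives $\ell(\cK-D+(r-1)P)\geq1$. Both $D-(r+1)P$ and $\cK-D+(r-1)P$ have degree $g-2$.

Embed the curve $C$ of $F$ in its Jacobian, and let $Z$ be the sum of $g-2$ copies of $C$. The degrees of $C$ and $Z$ depend only on $g$. We have shown that
$$-(r+1)P\in Z+a\qquad\text{or}\qquad(r-1)P\in Z+a',$$
where $a$ and $a'$ do not depend on $P$. Theorem \ref{abelian} applies to both conditions.
\end{proof}

\section{The number of Weierstrass points}

\begin{cor}\label{count}
Let $\deg D\geq2g-1$ and $r=\deg D-g+1$. The number $N$ of distinct Weierstrass points of $D$ satisfies
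$$gr^2-g^2c(g)\leq N\leq gr^2.$$
In particular, for $n\geq2$, the number of distinct Weierstrass points of order $n$ differs from $g(g-1)^2(2n-1)^2$ by at most $g^2c(g)$.
\end{cor}
\begin{proof}
Riemann--Roch gives $j_i=i$ for $i<r-g$, and $j_{r-1}\leq\deg D$ gives $j_i-i\leq g$ for all $i$. So every weight is at most $g^2$. Now use (\ref{total}) and Theorem \ref{main}.
\end{proof}

If the curve and the divisor are defined over a subfield of $K$, the Galois group permutes the non-simple points. Each of them therefore has degree at most $c(g)$ over that subfield. We also recover the following theorem of \cite{Ku}.

\begin{cor}[Uniform Manin--Mumford]\label{MM}
For every place $P_0$ of $F$, there are at most $c(g)$ places $P$ such that the class of $P-P_0$ has finite order.
\end{cor}
\begin{proof}
Given finitely many such places, choose $m\geq2g-1$ with $mP\sim mP_0$ for all of them. For $D=mP_0$, each of them has $j_{r-1}=m$, and so has weight at least $g$.
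\end{proof}

\begin{remark}
The branch points of a hyperelliptic curve show that $c(g)\geq2g+2$. Over the algebraic closure of a finite field every divisor class of degree zero has finite order, so the conclusion of Corollary \ref{MM} fails there. We have not proved Theorem \ref{abelian} for arbitrary subvarieties of codimension two: the use of Lemma \ref{form}(ii) requires $C-C+W\neq A$.
\end{remark}

\section{Totally ramified places of Kummer extensions}

Let $E/K$ be a function field of genus $\gamma\geq2$, and let $F/E$ be a Kummer extension of degree $m$, given by $y^m=f$. For a place $Q$ of $E$ put $\lambda_Q=v_Q(f)$. With $\{\cdot\}$ denoting the fractional part, define
$$d_t=\gamma-1+\sum_Q\Big\{\frac{t\lambda_Q}{m}\Big\},\qquad1\leq t\leq m-1.$$
The bound in the next theorem depends neither on the number of branch points nor on the genus of $F$.

\begin{theorem}\label{kummer}
With at most $\gamma^3+m\,c(\gamma)$ exceptions, the gaps at a totally ramified place $P|Q$ are as follows.
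\begin{enumerate}
\item[(i)] The gaps divisible by $m$ are $m,2m,\dots,\gamma m$.
\item[(ii)] Let $1\leq s,t\leq m-1$ satisfy $s+t\lambda_Q\equiv0\bmod m$. The gaps congruent to $s$ are the numbers $s+im$ with $0\leq i\leq d_t-2$, together with exactly one of $s+(d_t-1)m$ and $s+d_tm$.
\end{enumerate}
\end{theorem}
\begin{proof}
We decompose into eigenspaces, as in \cite{ABQ}. For a differential $\eta$ of $E$, the differential $\eta/y^t$ of $F$ is regular if and only if $v_Q(\eta)\geq\lfloor t\lambda_Q/m\rfloor$ for all $Q$. So the eigenspaces of regular differentials correspond to the divisors
$$D_t=\cK_E-\sum_Q\Big\lfloor\frac{t\lambda_Q}{m}\Big\rfloor Q,\qquad0\leq t\leq m-1.$$
Since $\sum\lambda_Q=0$, we have $\deg D_t=2\gamma-2+\sum_Q\{t\lambda_Q/m\}$. If a totally ramified place exists and $t\neq0$, this exceeds $2\gamma-2$, and so $\ell(D_t)=d_t$.

The gaps at $P$ are the orders of the regular differentials, increased by one. If $v_Q(\eta)=j+\lfloor t\lambda_Q/m\rfloor$, then
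$$v_P(\eta/y^t)+1=m\Big(j+1-\Big\{\frac{t\lambda_Q}m\Big\}\Big).$$
As $\lambda_Q$ is prime to $m$, different values of $t$ give different classes modulo $m$. Hence the gaps in the class of $s$ are the numbers $s+jm$, where $j$ runs over the orders of $D_t$ at $Q$. The gaps divisible by $m$ are $m$ times the gaps at $Q$.

Now discard the ordinary Weierstrass points of $E$ and the non-simple Weierstrass points of $D_1,\dots,D_{m-1}$. By Theorem \ref{main}, these are at most $\gamma^3+m\,c(\gamma)$ places. At any other place, the orders of $D_t$ are $0,\dots,d_t-2$ and one of $d_t-1$ and $d_t$.
\end{proof}

For a double covering of genus $g$, Torres \cite{To} showed that the weight at a ramified place lies between $\binom{g-2\gamma}2$ and $\binom{g-2\gamma}2+2\gamma^2$. Over an elliptic curve only two weights occur \cite{Ka,Ga}. The same is true over every base, apart from boundedly many places.

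\begin{cor}
Let $F/E$ be a quadratic extension, where $F$ has genus $g$ and $E$ has genus $\gamma\geq2$. With at most $\gamma^3+2c(\gamma)$ exceptions, every ramified place has Weierstrass weight
$$\binom{g-2\gamma}2\qquad\text{or}\qquad\binom{g-2\gamma}2+2.$$
\end{cor}
\begin{proof}
Here $d_1=g-\gamma$. By Theorem \ref{kummer}, the sum of the gaps is $\gamma(\gamma+1)+(g-\gamma)^2$ or this number plus $2$. Subtracting $g(g+1)/2$ gives the result.
\end{proof}

\end{document}
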